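# A Robinson–Schensted correspondence for $\mathfrak q(n)$: growth of weight multiplicities and primitive ideals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gorelik and Grantcharov classified the simple highest weight $\mathfrak q(n)$-modules with bounded weight multiplicities. We determine the exact order of growth of the weight multiplicities of every simple highest weight $\mathfrak q(n)$-module, together with its Gelfand–Kirillov dimension and annihilator variety. We also decide when two such modules have the same annihilator, which classifies the primitive ideals of $U(\mathfrak q(n))$. All answers come from one insertion algorithm, built from the star action, and hold for arbitrary complex highest weights.

## 1. Introduction

Let $\mathfrak g=\mathfrak q(n)$ over $\mathbb C$, with even part $\mathfrak g_0=\mathfrak{gl}_n$. Put $U=U(\mathfrak g)$ and $U_0=U(\mathfrak g_0)$. All $\mathfrak g$-modules are $\mathbb Z_2$-graded, and simple ones are considered up to parity change. For $\lambda\in\mathbb C^n$, let $L(\lambda)$ be the simple module of highest weight $\lambda$, and let $J(\lambda)=\operatorname{Ann}_UL(\lambda)$.

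### 1.1. Previous results

Penkov [Pe] determined when $L(\lambda)$ is finite-dimensional. Gorelik and Grantcharov [GG] introduced the star action and determined when $L(\lambda)$ is bounded. Gelfand–Kirillov dimensions of simple highest weight modules are known for $\mathfrak{gl}_n$ (Joseph; see [Ja, BX]). Jiang [Ji] recently computed them for basic classical Lie superalgebras, a class that excludes $\mathfrak q(n)$.

Joseph [Jo1] classified the primitive ideals for $\mathfrak{gl}_n$ by Young tableaux. Musson [Mu] proved the super analogue of Duflo's theorem, and Letzter [Lt] classified the primitive ideals for superalgebras of type I. Coulembier [Co] described the primitive spectrum of the basic classical superalgebras and explicitly left out the queer case. For $\mathfrak q(n)$, the best results I know are those of Mazorchuk [Ma] for $n=2$, and of Coulembier and Mazorchuk [CM] for generic weights and regular strongly typical blocks.

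### 1.2. The algorithm

We regard weights as words with complex letters. A *coset* is an element of $\mathbb C/\mathbb Z$. Write $a>b$ if $a-b\in\mathbb Z_{>0}$, and $a\succ b$ if $a>b$ or $a=b=0$. Define an involution
$$
R(a,b)=\begin{cases}(b,a),&a+b\ne0,\\ (b-1,a+1),&a+b=0.\end{cases}
$$
The star action $\lambda\mapsto s_i*\lambda$ of [GG] applies $R$ in positions $i,i+1$.

A triple $(a,b,c)$ of letters from one coset is a *valley* if $a\succ b\not\succ c$, and a *peak* if $a\not\succ b\succ c$. For a valley, write $R(b,c)=(c',b')$ and use the first applicable line of
$$
K(a,b,c)=\begin{cases}
(-1,1,0)&\text{if }(a,b,c)=(0,-1,1),\\
(a,c',b')&\text{if }a\not\succ c',\\
(R(a,b),c)&\text{if }a\succ c'.
\end{cases}
$$
We shall see that $K$ is a bijection from valleys to peaks. A *move* applies $K$ or $K^{-1}$ to three consecutive letters of a word.

**Sorting.** Fix a total order on the cosets. A word is *sorted* if the cosets of its letters weakly increase. To sort $\lambda$, repeatedly apply $R$ to the leftmost adjacent pair whose cosets are out of order. The result is a concatenation of blocks $\lambda^\omega$, one for each coset $\omega$ that occurs.

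**Insertion.** A *column* is a word $c_1\succ\dots\succ c_k$, drawn from top to bottom. To insert a letter $a$ into a list of columns $(C_1,C_2,\dots)$, proceed as follows.

* If $C_1a$ is a column, replace $C_1$ by $C_1a$ and stop. This includes the case where $C_1$ is empty.
* Otherwise let $k$ be the height of $C_1$. Apply $K$ to the word $C_1a$ in positions $(k-1,k,k+1)$, then $(k-2,k-1,k)$, and so on down to $(1,2,3)$. For $k=1$ do nothing. Write the result as $a'C_1'$, with $a'$ a letter. Replace $C_1$ by $C_1'$ and insert $a'$ into $(C_2,C_3,\dots)$.

Insert the letters of $\lambda^\omega$ from left to right into the empty list. This gives a tableau $P^\omega$, and a standard tableau $Q^\omega$ recording the order in which boxes were created. Put
$$P(\lambda)=(P^\omega)_\omega,\qquad Q(\lambda)=(Q^\omega)_\omega .$$

For $\omega\ne-\omega$ this is ordinary Schensted insertion. For $\omega=\mathbb Z$ and $\omega=\frac12+\mathbb Z$, the moves are Lecouvey's plactic relations of types $B$ and $C$, with the alphabet reversed and the contraction relations omitted. The insertion is then his insertion for Kashiwara–Nakashima tableaux of infinite rank [Le1, Le2, Le3]. So the combinatorics is Lecouvey's, and what is new is its meaning for $\mathfrak q(n)$. Our proofs do not depend on his results.

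### 1.3. New results

**Theorem A.** *The algorithm is well defined for every $\lambda\in\mathbb C^n$. Let $h_1,\dots,h_m$ be the heights of all columns of all tableaux in $P(\lambda)$, and put $d=\sum_{p<q}h_ph_q$.*

1. *The associated variety of $J(\lambda)\cap U_0$ is the closure of the nilpotent orbit whose Jordan type has column heights $h_1,\dots,h_m$. Moreover, $\operatorname{GKdim}L(\lambda)=d$.*
2. *If $L(\lambda)$ is infinite-dimensional, then as $N\to\infty$,*
$$\max_{\operatorname{ht}\beta\le N}\ \dim L(\lambda)_{\lambda-\beta}\ \asymp\ N^{\,d-n+1}.$$
3. *In particular, $L(\lambda)$ is bounded if and only if $m=1$, or $m=2$ and the heights are $n-1$ and $1$.*

Here $\asymp$ means that the ratio stays between two positive constants. The infinite-dimensional modules classified in [GG] are those with exponent zero in (2).

**Theorem B.** *For $\lambda,\mu\in\mathbb C^n$ the following are equivalent.*

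1. *$J(\lambda)=J(\mu)$.*
2. *$P(\lambda)=P(\mu)$.*
3. *$\lambda$ and $\mu$ are connected by moves and by applications of $R$ to adjacent letters from different cosets.*

*For given $\lambda$ there are exactly $n!/H$ such weights $\mu$, where $H$ is the product of all hook lengths of all tableaux in $P(\lambda)$. The rule $J(\lambda)\mapsto P(\lambda)$ is a bijection from the set of annihilators of simple $\mathfrak q(n)$-modules onto $P(\mathbb C^n)$.*

**Theorem C.** *Let $\lambda,\mu$ be sorted. Then $Q(\lambda)=Q(\mu)$ if and only if each of $L(\lambda),L(\mu)$ is a subquotient of the tensor product of the other with a finite-dimensional $\mathfrak g$-module whose weights lie in $\mathbb Z^n$.*

**Examples.** The weight $(1,-1,1,-1)$ gives the columns $(2,1,-1)$ and $(-2)$. It is therefore bounded, as observed in [GG].

The weight $(0,-1,1,-1,1)$ gives the columns $(2,1,0)$ and $(-1,-2)$. Its module has Gelfand–Kirillov dimension $6$, and its weight multiplicities grow quadratically. Exactly four other weights give the same annihilator:
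$$(0,-1,-2,2,1),\quad(-1,1,0,-1,1),\quad(-1,1,-1,1,0),\quad(-1,-2,2,1,0).$$

**Method.** We compare $L(\lambda)$ with one of its simple $\mathfrak g_0$-submodules, without computing that submodule. Section 4 adapts the wall-crossing argument behind Vogan's generalized $\tau$-invariant [Vo]; for bounded modules, a version of its uniqueness statement appears in [GG, §6]. Section 6 adapts the centralizer argument of Harish-Chandra and Lepowsky–McCollum [LM]. No character formula for $\mathfrak q(n)$ is needed beyond $n=2$.

## 2. Notation and quoted results

Let $\alpha_i=\varepsilon_i-\varepsilon_{i+1}$, let $\Gamma=\sum_i\mathbb Z_{\ge0}\alpha_i$, and let $f_i\in\mathfrak g_0$ be a root vector of weight $-\alpha_i$. A module is *$i$-finite* if $f_i$ acts locally nilpotently, and *$i$-free* if $f_i$ acts injectively. A simple module is one or the other. The same dichotomy holds for every even root vector.

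Let $\mathcal O_0$ be the BGG category of $\mathfrak g_0$. Each $L(\lambda)$ restricts to an object of $\mathcal O_0$. Put $\rho=(n-1,\dots,1,0)$, and let $\dot L(x)$ be the simple $\mathfrak g_0$-module of highest weight $x-\rho$.

The letter $F$ always denotes a finite-dimensional rational $GL_n$-module. For $M,M'\in\mathcal O_0$, write $M\sqsubseteq M'$ if every composition factor of $M$ occurs in some $M'\otimes F$. This is a preorder, and we write $\approx$ for the associated equivalence relation. Let $\mathcal V(M)$ be the associated variety of $\operatorname{Ann}_{U_0}M$.

The *classical algorithm* is that of §1.2 with $\succ$ replaced by $>$, with $R$ replaced by the transposition, and with the first line in the definition of $K$ omitted. Its moves are the Knuth moves. Its insertion is Schensted column insertion for the reversed order, and its recording tableau is the usual Robinson–Schensted recording tableau. We write $\dot K,\dot P,\dot Q$ for its move and outputs, and $\operatorname{sh}$ for the shape. Partitions are compared in the dominance order. The *reading word* of a tableau with columns $C_1,\dots,C_m$ is $C_m\cdots C_1$.

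We use the following known facts.

**(F0) Tableaux** [Fu]. For words in one coset, $x\mapsto(\dot P(x),\dot Q(x))$ is a bijection onto pairs of a semistandard and a standard tableau of the same shape. Words with the same $\dot P$ are connected by Knuth moves. Reading words of semistandard tableaux of the same shape have the same $\dot Q$.

A weakly decreasing word $\xi$ whose letter multiplicities form the partition $\nu$ has shape $\nu$. Every rearrangement $y$ of $\xi$ has $\operatorname{sh}(y)\ge\nu$, and equality forces $\dot P(y)=\dot P(\xi)$.

**(F1) Rank one** [Pe; Ma; GG, §§2.4, 4.1]. The module $L(\lambda)$ is $i$-finite if and only if $\lambda_i\succ\lambda_{i+1}$. The module $\dot L(x)$ is $i$-finite if and only if $x_i>x_{i+1}$.

Let $L$ be an $i$-free module of either kind, with highest weight $\eta$. For some $k>0$, the multiplicities of $\eta,\eta-\alpha_i,\eta-2\alpha_i,\dots$ are

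* $k,2k,2k,\dots$ if $L=L(\eta)$ and $\eta_i+\eta_{i+1}\ne0$ (the *typical case*);
* $k,k,k,\dots$ otherwise.

These are the characters for $\mathfrak q(2)$ and $\mathfrak{gl}_2$, applied to the simple module for the rank one Levi subalgebra formed by these weight spaces.

**(F2) Varieties** ([Ja, Jo3]; see [BX, PP] for singular and nonintegral weights). For nonzero $M\in\mathcal O_0$ we have $\operatorname{GKdim}M=\frac12\dim\mathcal V(M)$. If $M\sqsubseteq M'$, then $\mathcal V(M)\subseteq\mathcal V(M')$. The variety $\mathcal V(\dot L(x))$ is the closure of the nilpotent orbit whose Jordan type has the same multiset of column heights as $\dot P(x)$.

**(F3) Cells.** Let $x,y$ be sorted, with $x-y\in\mathbb Z^n$.

* $\dot L(x)\approx\dot L(y)$ if and only if $\dot Q(x)=\dot Q(y)$.
* If $\dot L(y)\sqsubseteq\dot L(x)$, then $\operatorname{sh}(y^\omega)\le\operatorname{sh}(x^\omega)$ for every $\omega$. If all these shapes are equal, then $\dot Q(y)=\dot Q(x)$.

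For permutations of $\rho$, the relation $\sqsubseteq$ is a one-sided Kazhdan–Lusztig preorder (see [MS]), and these are the standard properties of cells in $S_n$ [KL, Ge].

Here is the reduction to that case. For one coset, twist by a character to make $x$ integral. Let $\tilde x$ be its standardization, with equal letters numbered increasingly from left to right. Translation takes $\dot L(\tilde x)$ to $\dot L(x)$, so adjunction gives $\dot L(\tilde x)\approx\dot L(x)$. Also $\dot Q(\tilde x)=\dot Q(x)$.

For several cosets, $\dot L(x)$ is parabolically induced from $\boxtimes_\omega\dot L(x^\omega)$, up to determinant twists. Indeed, every composition factor of the induced module is labelled by a blockwise permutation of $x$, so it meets the top layer, which is simple. Every irreducible rational representation of the Levi subgroup occurs in some $F$. Hence $\sqsubseteq$ can be tested block by block.

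**(F4) Dominant Verma modules** [Jo2; Ja, 6.9]. Call $\xi$ *dominant* if there are no $i<j$ with $\xi_j>\xi_i$. Then the Verma module $\Delta$ of highest weight $\xi-\rho$ is the projective cover of $\dot L(\xi)$ in $\mathcal O_0$. Every $\operatorname{ad}\mathfrak g_0$-finite linear endomorphism of $\Delta$ is given by an element of $U_0$. Consequently, for finite-dimensional $E$, every $\mathfrak g_0$-map $\Delta\to E\otimes\Delta$ has the form
$$v\mapsto\sum_ke_k\otimes u_kv\qquad(e_k\in E,\ u_k\in U_0).$$

**(F5) Twisting** [AS; CM, §5]. Let $L$ be an $i$-free simple highest weight module over $\mathfrak g$ or $\mathfrak g_0$. Let $T_iL$ be $L[f_i^{-1}]/L$, twisted by conjugation with the permutation matrix $s_i$. Then $T_iL$ has finite length, and its composition factors are simple highest weight modules.

## 3. Twisting a simple module

In Sections 3 and 4, "simple module" means a simple highest weight module over a fixed $\mathfrak k\in\{\mathfrak g,\mathfrak g_0\}$.

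Let $\mathsf D=\sum_{w\in S_n}\operatorname{sgn}(w)e^{w\rho}$. For $M\in\mathcal O_0$ put $[M]=\mathsf D\cdot\operatorname{ch}M$. This is a finite sum in the group ring $\mathbb Z[\mathbb C^n]$, on which $S_n$ acts by permuting coordinates. The classes of the simple $\mathfrak k$-modules are linearly independent, and $[M\otimes F]=\operatorname{ch}F\cdot[M]$.

**Lemma 3.1.** *Let $L$ be an $i$-free simple module of highest weight $\eta$.*

1. *$\operatorname{Ann}L\subseteq\operatorname{Ann}T_iL$.*
2. *$[T_iL]=s_i[L]$, and all weights of $T_iL$ lie in $\eta-\Gamma+\mathbb C\alpha_i$.*
3. *If $L=L(\lambda)$, then $L(s_i*\lambda)$ occurs in $T_iL$. If $L=\dot L(x)$, then $\dot L(s_ix)$ occurs in $T_iL$.*

*Proof.* Put $f=f_i$, $I=\operatorname{Ann}L$ and $M=L[f^{-1}]$.

(1) Since $\operatorname{ad}f$ is locally nilpotent, for $u\in I$ and $k\ge0$ we have $f^Nu\in If^k$ when $N$ is large. So $I$ kills $M$. Two-sided ideals are stable under the adjoint action of $GL_n$, so $I$ kills $T_iL$.

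(2) By the PBW theorem, the multiplicities of $L$ are bounded along each $\alpha_i$-string. Since $f$ is injective, they weakly increase down the string. The multiplicities of $M$ on that string all equal their limit. Thus $(1-e^{-\alpha_i})\operatorname{ch}M=0$, and hence $\mathsf D\operatorname{ch}M=0$. Both claims now follow from $s_i\mathsf D=-\mathsf D$ and
$$\operatorname{ch}T_iL=s_i(\operatorname{ch}M-\operatorname{ch}L).$$

(3) By (F1), the lowest weight of $M/L$ on the line $\eta+\mathbb C\alpha_i$ is $\eta$ in the typical case, and $\eta+\alpha_i$ otherwise. So the highest weight of $T_iL$ on this line is $s_i\eta$ or $s_i\eta-\alpha_i$, respectively. By (2) this weight is maximal among all weights of $T_iL$. It is therefore the highest weight of a composition factor. ∎

If $\lambda_i-\lambda_{i+1}\notin\mathbb Z$, then both $L(\lambda)$ and $L(s_i*\lambda)$ are $i$-free. The lemma then gives the known equality (cf. [GG, CM])
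$$J(\lambda)=J(s_i*\lambda).\tag{3.1}$$
In particular, sorting preserves annihilators.

Call a module *$i$-integral* if its weights $\eta$ satisfy $\eta_i-\eta_{i+1}\in\mathbb Z$. An $i$-finite simple module $L$ is $i$-integral and has $s_i$-invariant character, so $s_i[L]=-[L]$. We need a converse for linear combinations.

**Lemma 3.2.** *Let $v=\sum m_L[L]$ be a finite sum over $i$-integral simple modules. If $s_iv=-v$, then every $L$ with $m_L\ne0$ is $i$-finite.*

*Proof.* Subtract the $i$-finite terms, and suppose that $v\ne0$ remains. Write $\alpha=\alpha_i$.

Since $v$ is anti-invariant and $i$-integral, it equals $e^{\alpha/2}-e^{-\alpha/2}$ times an $s_i$-invariant finite sum. The reflection $s_i$ permutes the positive roots other than $\alpha$. The product formula for $\mathsf D$ therefore shows that the formal character $\psi=\sum m_L\operatorname{ch}L$ is $s_i$-invariant.

Among the highest weights that occur, choose $\eta$ maximal modulo $\mathbb C\alpha$. Only modules with highest weight on the string $\eta+\mathbb Z\alpha$ contribute to $\psi$ on that string. Put $t=e^{-\alpha}$. By (F1), the restriction of $\psi$ to the string is
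$$e^\eta p(t)\frac{1+t}{1-t}\quad\text{in the typical case},\qquad e^\eta\frac{p(t)}{1-t}\quad\text{otherwise},$$
where $p$ is a nonzero Laurent polynomial.

All contributing modules are $i$-free. So by (F1), every weight $\zeta$ in this restriction satisfies $\zeta_i-\zeta_{i+1}\le0$, with strict inequality outside the typical case. The string is $s_i$-stable, so invariance allows only a weight with $\zeta_i=\zeta_{i+1}$.

Outside the typical case this forces $p=0$. In the typical case it gives $p(t)(1+t)=ct^r(1-t)$ for some $c$ and $r$. Setting $t=-1$ gives $c=0$, so again $p=0$. This is a contradiction. ∎

Put $\partial_i=s_i-1$. For an $i$-free, $i$-integral simple module $L$, the element $\partial_i[L]=[T_iL]-[L]$ is anti-invariant under $s_i$. Lemma 3.2 gives the following.

**Corollary 3.3.** *If $L$ is simple, $i$-free and $i$-integral, then $\partial_i[L]=[T_iL]-[L]$ is a nonnegative integer combination of classes of $i$-finite simple modules.* ∎

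## 4. Moves preserve annihilators

**Lemma 4.1.** *If $t=(a,b,c)$ is a valley, then $K(t)$ is a peak.*

*Proof.* This is clear for $t=(0,-1,1)$, so exclude that triple. We have $a\ge b\le c$, and $(b,c)\ne(0,0)$.

*Case $a\succ c$.* Then $a>b$ and $a\succ c'$. So $K(t)$ is $(b,a,c)$ or $(b-1,a+1,c)$, and both are peaks.

*Case $a\not\succ c$ and $b+c\ne0$.* Then $K(t)=(a,c,b)$ and $b\le a\le c$. Equality $b=c$ would force $a=b=c=0$. So $c>b$, and $K(t)$ is a peak.

*Case $a\not\succ c$ and $b=-c$.* Then $1-c\le a\le c$ and $(c',b')=(c-1,1-c)$. If $a=c$, then $K(t)=(-c-1,c+1,c)$ is a peak. If $a\le c-1$, then $a\not\succ c-1$ because $t\ne(0,-1,1)$. Also $1-c\le c-1$ gives $c-1\succ1-c$. So $K(t)=(a,c-1,1-c)$ is a peak. ∎

Fix $1\le i\le n-2$ and put $j=i+1$. Consider the simple modules whose highest weights have coordinates $i,i+1,i+2$ in one coset. Among these, let

* $\mathcal A$ consist of the $i$-finite, $j$-free modules;
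* $\mathcal B$ consist of the $i$-free, $j$-finite modules;
* $\mathcal C$ consist of the modules that are both $i$-finite and $j$-finite.

By (F1), $\mathcal A$ and $\mathcal B$ correspond to valleys and peaks in positions $i,i+1,i+2$. For $\mathfrak k=\mathfrak g_0$ these are classical valleys and peaks. Below, $K$ and $\dot K$ act in those positions.

**Proposition 4.2.** *There is a bijection $\kappa:\mathcal A\to\mathcal B$ such that, for all $L\in\mathcal A$,*
$$\partial_j[L]\equiv[\kappa L],\qquad\partial_i[\kappa L]\equiv[L]\pmod{\mathbb Z\mathcal C}.$$
*It satisfies $\operatorname{Ann}\kappa L=\operatorname{Ann}L$. It is given by $\kappa L(\lambda)=L(K\lambda)$ and $\kappa\dot L(x)=\dot L(\dot Kx)$.*

*Proof.* Both $\partial_i$ and $\partial_j$ act as $-2$ on $\mathbb Z\mathcal C$. By Corollary 3.3 they induce, modulo $\mathbb Z\mathcal C$, homomorphisms of free commutative monoids
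$$\partial_j:\mathbb N\mathcal A\to\mathbb N\mathcal B,\qquad\partial_i:\mathbb N\mathcal B\to\mathbb N\mathcal A.$$
Let $v=[L]$ with $L\in\mathcal A$. Since $s_iv=-v$,
$$w:=\partial_i\partial_jv-v=s_is_jv-s_jv+v.$$
The braid relation gives $s_jw=-w$. Since $w\in\mathbb Z\mathcal A+\mathbb Z\mathcal C$, Lemma 3.2 shows that $w\in\mathbb Z\mathcal C$. The same argument applies with $i,j$ interchanged. So the two monoid homomorphisms are mutually inverse, and they restrict to a bijection $\kappa$ between the free generators.

Thus $\kappa L$ is the unique factor of $T_jL$ in $\mathcal B$, and $L$ is the unique factor of $T_i\kappa L$ in $\mathcal A$. Lemma 3.1(1) gives equality of the annihilators. Lemma 3.1(3) gives:

$(\dagger)$ If $L(\lambda)\in\mathcal A$, $L(\mu)\in\mathcal B$ and $\mu\in\{s_i*\lambda,\ s_j*\lambda\}$, then $\kappa L(\lambda)=L(\mu)$.

The same statement holds for $\mathfrak g_0$ with ordinary transpositions, and it proves the formula for $\kappa\dot L(x)$. Together with Lemma 4.1, $(\dagger)$ proves the formula for $\kappa L(\lambda)$ unless the valley is $(0,-1,1)$.

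In that case write $\kappa L(\lambda)=L(\mu)$. By Lemma 3.1(2),
$$\lambda-\mu\in\Gamma+\mathbb C\alpha_j,\qquad\mu-\lambda\in\Gamma+\mathbb C\alpha_i.$$
So $\mu$ agrees with $\lambda$ outside positions $i,i+1,i+2$, and in these positions it has a peak $t$.

Suppose $t\ne(-1,1,0)$. The involution $(a,b,c)\mapsto(-c,-b,-a)$ interchanges valleys with peaks, $s_1*$ with $s_2*$, and $(0,-1,1)$ with $(-1,1,0)$. So by Lemma 4.1, one of $s_1*t$ and $s_2*t$ is a valley. By $(\dagger)$ and the injectivity of $\kappa$, that valley is $(0,-1,1)$. Hence $t$ is $(-1,0,1)$ or $(0,0,0)$. Neither is a peak, which is a contradiction. So $t=(-1,1,0)$. ∎

In particular, $K$ is a bijection from valleys to peaks, and **moves preserve $J(\lambda)$**.

## 5. Proofs of Theorems A and C

Call $x\in\mathbb C^n$ a *model* of $\lambda$ if $\dot L(x)\approx L(\lambda)$.

**Proposition 5.1.** *Every weight $\lambda$ has a model. Let $x$ be one.*

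1. *We have $x-\lambda\in\mathbb Z^n$. Moreover, $\lambda_i\succ\lambda_{i+1}$ if and only if $x_i>x_{i+1}$.*
2. *A move applies to $\lambda$ exactly when the corresponding classical move applies to $x$ in the same positions. The moved word $x'$ is a model of the moved weight $\lambda'$.*

*Proof.* Take a simple $\mathfrak g_0$-submodule $S$ of the even or odd part of $L(\lambda)$. Then $L(\lambda)$ is a quotient of $U\otimes_{U_0}S$, which is isomorphic to $\Lambda(\mathfrak g_{\bar1})\otimes S$ as a $\mathfrak g_0$-module. So $S\approx L(\lambda)$, and models exist.

Equivalent modules have the same weights modulo $\mathbb Z^n$ and are $i$-finite for the same $i$. With (F1), this proves (1) and the first sentence of (2).

Use the notation of Section 4, with dots on the sets belonging to $\mathfrak g_0$. The group $\mathbb Z\dot{\mathcal C}$ contains $\mathbb Z\mathcal C$. It is stable under $\partial_j$ and under multiplication by $\operatorname{ch}F$.

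Let $L\in\mathcal A\cup\dot{\mathcal A}$. All $\mathfrak g_0$-composition factors of $L\otimes F$ lie in $\dot{\mathcal A}\cup\dot{\mathcal C}$. Since $\operatorname{ch}F$ is symmetric, Proposition 4.2 gives, modulo $\mathbb Z\dot{\mathcal C}$,
$$[\kappa L\otimes F]\equiv\operatorname{ch}F\cdot\partial_j[L]=\partial_j[L\otimes F]\equiv\sum_{S\in\dot{\mathcal A}}[L\otimes F:S]\,[\kappa S].$$
Therefore, for $S\in\dot{\mathcal A}$ and $L\in\mathcal A\cup\dot{\mathcal A}$,
$$S\sqsubseteq L\iff\kappa S\sqsubseteq\kappa L.\tag{5.1}$$

Now let $L\in\mathcal A$. Take any simple $\mathfrak g_0$-modules equivalent to $L$ and to $\kappa L$. By (1) they have the form $S$ and $\kappa S'$, with $S,S'\in\dot{\mathcal A}$. By (5.1), $S'\sqsubseteq L\sqsubseteq S$. Applying (5.1) again gives
$$\kappa S'\sqsubseteq\kappa S\sqsubseteq\kappa L\sqsubseteq\kappa S'.$$
Thus $\kappa S\approx\kappa L$. Also $\kappa S\approx\kappa S'$, so $S'\approx S\approx L$. This proves (2) for both $K$ and $K^{-1}$. ∎

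**Corollary 5.2.** *Let $\lambda$ be sorted, with model $x$. Then the algorithm is well defined on $\lambda$, and $Q(\lambda)=\dot Q(x)$.*

*Let $w(\lambda)$ and $\dot w(x)$ be the concatenations, in coset order, of the reading words of the tableaux in $P(\lambda)$ and in $\dot P(x)$. Then $w(\lambda)$ is obtained from $\lambda$ by moves, and $\dot w(x)$ is a model of $w(\lambda)$.*

*Proof.* Record each stage of the algorithm as a word of length $n$. In each block, write the reading word of the current columns, followed by the letters not yet inserted. Place a letter that is being inserted immediately after its target column.

This word changes only by moves. Every decision of the algorithm depends only on whether $\succ$ holds between two adjacent letters. The classical algorithm on $x$ has the same description, with $>$ in place of $\succ$, and is well defined.

By Proposition 5.1 and induction on the number of steps, the current word for $x$ is always a model of the current word for $\lambda$. So the two algorithms make the same decisions, every prescribed move applies, and the new columns are indeed columns. The assertions follow. ∎

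### Proof of Theorem A

(1) By (3.1), sorting does not change $\mathcal V(L(\lambda))$. For sorted $\lambda$ with model $x$, we have $\mathcal V(L(\lambda))=\mathcal V(\dot L(x))$. Corollary 5.2 and (F2) identify this variety as stated. Its dimension is $n^2-\sum h_p^2=2d$.

Since $U$ is finite over $U_0$, the Gelfand–Kirillov dimension of $L(\lambda)$ can be computed over $U_0$. By (F2) it equals $d$.

(2) Put $L=L(\lambda)$, and call $\operatorname{ht}\beta$ the *depth* of the weight $\lambda-\beta$. Let $g(N)$ be the sum, and $M(N)$ the maximum, of the multiplicities of the weights of depth at most $N$.

For some $N_0$, the span $V$ of the weight spaces of depth at most $N_0$ generates $L$ over $U_0$. This span is stable under the even Borel subalgebra. By PBW, $(U_0)_{\le N}V$ contains all weight spaces of depth at most $N$, and it involves only depths at most $N_0+(n-1)N$. Its dimension is eventually a polynomial in $N$ of degree $d$. Hence $g(N)\asymp N^d$.

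There are at most $(N+1)^{n-1}$ weights of depth at most $N$. So $M(N)\ge g(N)/(N+1)^{n-1}$, which is the lower bound.

Since $L$ is infinite-dimensional, it is $i$-free for some $i$. Consider the $n-1$ linearly independent positive roots
$$\varepsilon_i-\varepsilon_q\quad(q>i),\qquad\varepsilon_p-\varepsilon_{i+1}\quad(p<i).$$
For each such root $\gamma$, the root $s_\gamma\alpha_i$ is negative. All $\lambda-k\alpha_i$ with $k\ge0$ are weights of $L$, whereas $s_\gamma(\lambda-k\alpha_i)$ is not a weight for large $k$. So the even root vector of weight $-\gamma$ is not locally nilpotent on $L$, and it therefore acts injectively.

Take a weight $\eta$ of depth at most $N$ with multiplicity $M(N)$. The $(N+1)^{n-1}$ weights $\eta-\sum_\gamma k_\gamma\gamma$ with $0\le k_\gamma\le N$ are distinct. Each has depth at most $n^2N$ and multiplicity at least $M(N)$. Thus $(N+1)^{n-1}M(N)\le g(n^2N)$, which is the upper bound.

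(3) If $m=1$, then $d=0$ and $L(\lambda)$ is finite-dimensional. If $m\ge2$, then $d\ge h_1(n-h_1)\ge n-1$. Equality holds throughout exactly when $m=2$ and the heights are $n-1$ and $1$. Now apply (2). ∎

### Proof of Theorem C

Either condition implies $\lambda-\mu\in\mathbb Z^n$. By Corollary 5.2 and (F3), $Q(\lambda)=Q(\mu)$ is equivalent to $L(\lambda)\approx L(\mu)$. The subquotient condition implies this equivalence by restriction to $\mathfrak g_0$.

Conversely, suppose $L(\mu)\sqsubseteq L(\lambda)$. A homogeneous simple $\mathfrak g_0$-submodule $S$ of $L(\mu)$ is a subquotient of some $L(\lambda)\otimes F$. The module $L(\mu)$ is a quotient of $U\otimes_{U_0}S$. Up to parity, the latter is a subquotient of
$$U\otimes_{U_0}(L(\lambda)\otimes F)\cong L(\lambda)\otimes(U\otimes_{U_0}F).$$
The module $U\otimes_{U_0}F$ is finite-dimensional, with weights in $\mathbb Z^n$. Interchanging $\lambda$ and $\mu$ finishes the proof. ∎

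## 6. Proof of Theorem B

The remaining task is to show that different tableaux give different ideals.

Given $F$, regarded as purely even, put $A=U\otimes\operatorname{End}F$. Define a homomorphism $\delta:U_0\to A$ by $\delta(X)=X\otimes1+1\otimes X$ for $X\in\mathfrak g_0$. Then $L(\lambda)\otimes F$ is a simple graded $A$-module with annihilator $J(\lambda)\otimes\operatorname{End}F$. Its usual $\mathfrak g_0$-action is given by $\delta$. In particular,
$$\operatorname{Ann}_{U_0}(L(\lambda)\otimes F)=\delta^{-1}\bigl(J(\lambda)\otimes\operatorname{End}F\bigr).\tag{6.1}$$

**Lemma 6.1.** *Let $\xi$ be dominant, let $\chi$ be the central character of $\dot L(\xi)$, and let $\lambda\ne\mu$. Suppose that for some $F$:*

* *$\dot L(\xi)$ occurs in $L(\lambda)\otimes F$;*
* *every $\mathfrak g_0$-composition factor of $L(\mu)\otimes F$ with central character $\chi$ is isomorphic to $\dot L(\xi)$.*

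*Then $J(\mu)\not\subseteq J(\lambda)$.*

*Proof.* Put $N=L(\lambda)\otimes F$ and $N'=L(\mu)\otimes F$. Since $A$ is a matrix algebra over $U$, these simple $A$-modules are not isomorphic, even up to parity. We construct an element of $A$ that kills $N'$ but not $N$.

Let $\Delta$ be as in (F4). Choose a nonzero $\mathfrak g_0$-map $\phi:\Delta\to N$ and a basis $\phi_1,\dots,\phi_r$ of $\operatorname{Hom}_{\mathfrak g_0}(\Delta,N')$. We may assume that each of these maps has purely even or purely odd image. Consider
$$\Phi=(\phi,\phi_1,\dots,\phi_r):\Delta\to N\oplus(N')^{\oplus r},$$
and change the parities of the summands so that its image is even. Then $A\Phi(\Delta)$ is a graded submodule of a semisimple graded module, and its projection to $N$ is nonzero. Since $N$ is not isomorphic to any other summand, $A\Phi(\Delta)$ contains $N\oplus0$.

Let $E=U_{\le n^2}\otimes\operatorname{End}F$. This is a finite-dimensional $\mathfrak g_0$-module under $\operatorname{ad}\circ\,\delta$. Induction on the PBW degree gives
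$$(1\otimes\operatorname{End}F)\,\delta(U_0)=U_0\otimes\operatorname{End}F.$$
Since $U=U_{\le n^2}U_0$, we get $A=E\,\delta(U_0)$. Hence
$$E\otimes\Delta\to A\Phi(\Delta),\qquad e\otimes v\mapsto e\Phi(v)$$
is a surjective $\mathfrak g_0$-map.

As $\Delta$ is projective, the map $(\phi,0,\dots,0)$ lifts to a map $\Delta\to E\otimes\Delta$. By (F4) the lift has the form $v\mapsto\sum_ke_k\otimes u_kv$. The element $b=\sum_ke_k\delta(u_k)$ of $A$ therefore satisfies
$$b\phi(v)=\phi(v),\qquad b\phi_l(v)=0\qquad(v\in\Delta,\ 1\le l\le r).$$

Let $N'_\chi$ be the summand of $N'$ with generalized $\mathfrak g_0$-central character $\chi$. All its composition factors are $\dot L(\xi)$. Since $\Delta$ is the projective cover of this module, $N'_\chi=\sum_l\phi_l(\Delta)$. So $bN'_\chi=0$.

Because $N'$ has finite length over $U_0$, there is a central element $z\in U_0$ with $\chi(z)=1$ that kills the summands of $N'$ belonging to all other central characters. Then $b\,\delta(z)$ kills $N'$ and acts as the identity on $\phi(\Delta)\ne0$. Thus $J(\mu)\otimes\operatorname{End}F\not\subseteq J(\lambda)\otimes\operatorname{End}F$. ∎

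Write $\nu^\omega(\lambda)$ for the shape of the $\omega$-component of $P(\lambda)$.

**Proposition 6.2.** *Let $\lambda,\mu$ be sorted, with $J(\lambda)=J(\mu)$. Then $\nu^\omega(\lambda)=\nu^\omega(\mu)$ for every $\omega$. If moreover $Q(\lambda)=Q(\mu)$, then $\lambda=\mu$.*

*Proof.* Choose a sorted word $\xi$ whose block $\xi^\omega$ is weakly decreasing, with letter multiplicities $\nu^\omega(\lambda)$. Then $\xi$ is dominant, and $\operatorname{sh}(\xi^\omega)=\nu^\omega(\lambda)$. Let $\chi$ be the central character of $\dot L(\xi)$.

Let $x$ be a model of $\lambda$. By (F0), some sequence $\sigma$ of classical moves takes $x$ to a word with recording tableaux $\dot Q(\xi)$. By Proposition 5.1, the corresponding moves apply to $\lambda$. They give a weight $\lambda'$ with $J(\lambda')=J(\lambda)$, and (F3) gives
$$L(\lambda')\approx\dot L(\xi).$$
Choose $F$ such that $\dot L(\xi)$ occurs in $L(\lambda')\otimes F$.

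By (6.1), the modules $L(\lambda')\otimes F$ and $L(\mu)\otimes F$ have the same annihilator in $U_0$. Both have finite length, so the same central characters occur in them. Hence $L(\mu)\otimes F$ has a factor $\dot L(y)$ with $y$ a permutation of $\xi$.

Since $y-\mu\in\mathbb Z^n$, the word $y$ is sorted. So each $y^\omega$ is a rearrangement of $\xi^\omega$. By (F0), (F3) and Corollary 5.2,
$$\nu^\omega(\lambda)\le\operatorname{sh}(y^\omega)\le\nu^\omega(\mu).$$
Interchanging $\lambda$ and $\mu$ proves the first assertion.

Now suppose $Q(\lambda)=Q(\mu)$. By Corollary 5.2 and (F3), $x$ is also a model of $\mu$. So $\sigma$ applies to $\mu$ and gives a weight $\mu'$ with $J(\mu')=J(\lambda')$ and $L(\mu')\approx\dot L(\xi)$.

Let $\dot L(y)$ be a factor of $L(\mu')\otimes F$ with central character $\chi$. As before, each $y^\omega$ is a rearrangement of $\xi^\omega$. Since $\dot L(y)\sqsubseteq\dot L(\xi)$,
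$$\operatorname{sh}(\xi^\omega)\le\operatorname{sh}(y^\omega)\le\operatorname{sh}(\xi^\omega).$$
So $\dot P(y)=\dot P(\xi)$ by (F0), and $\dot Q(y)=\dot Q(\xi)$ by (F3). Hence $y=\xi$.

Lemma 6.1 now forces $\lambda'=\mu'$. Moves are invertible, so $\lambda=\mu$. ∎

### Completion of the proof

**The equivalences.** The implication (2)⇒(3) follows from the definition of sorting and Corollary 5.2. The implication (3)⇒(1) follows from (3.1) and Proposition 4.2.

For (1)⇒(2), we may assume that $\lambda$ and $\mu$ are sorted. Let $x,y$ be models of them. By Proposition 6.2 and Corollary 5.2, the tableaux in $\dot P(x)$ and $\dot P(y)$ have the same shapes. So by (F0), $\dot w(x)$ and $\dot w(y)$ have the same recording tableaux. Corollary 5.2 then gives $Q(w(\lambda))=Q(w(\mu))$. Also
$$J(w(\lambda))=J(\lambda)=J(\mu)=J(w(\mu)).$$
Proposition 6.2 gives $w(\lambda)=w(\mu)$. Since the shapes agree, $P(\lambda)=P(\mu)$.

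**The count.** Let $\nu^\omega=\nu^\omega(\lambda)$ and $n_\omega=|\nu^\omega|$. By Proposition 6.2, the map $Q$ injects the sorted weights with annihilator $J(\lambda)$ into the tuples of standard tableaux of shapes $\nu^\omega$. It is surjective, because classical moves on a model reach every such tuple, and these moves can be copied on the weight by Proposition 5.1.

There are $n!/\prod n_\omega!$ arrangements of the cosets. For each arrangement, sorting is a fixed composition of involutions as in (3.1). It is therefore an annihilator-preserving bijection onto the sorted weights with the same multiset of cosets. The hook length formula gives the total $n!/H$.

**All primitive ideals.** Every annihilator of a simple $\mathfrak g$-module is some $J(\lambda)$. This is Musson's theorem [Mu]. Since $\mathfrak q(n)$ is not simple, we include a short argument.

Let $I$ be the annihilator of a simple module $M$. As $M$ is finitely generated over $U_0$, it has a homogeneous simple $\mathfrak g_0$-quotient $S$. Then $M$ embeds in the coinduced module $\operatorname{Coind}S$. By Duflo's theorem [Ja], $I_0:=\operatorname{Ann}_{U_0}S$ equals $\operatorname{Ann}_{U_0}\dot L(x)$ for some $x$.

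The modules $\operatorname{Coind}S$ and $\operatorname{Coind}\dot L(x)$ have the same annihilator, namely the largest two-sided ideal contained in $I_0U$. The second module has finite length and $I$ is graded prime. Hence $I\supseteq J(\lambda)$ for one of its factors $L(\lambda)$. Since $L(\lambda)\sqsubseteq\dot L(x)$ and $I\cap U_0\subseteq I_0$,
$$\operatorname{GKdim}U/J(\lambda)\le\operatorname{GKdim}U_0/I_0\le\operatorname{GKdim}U/I.$$
The algebra $U/J(\lambda)$ is noetherian, semiprime and graded prime. A nonzero graded ideal in it is essential, so it contains a regular element, and the quotient by it has smaller Gelfand–Kirillov dimension. Therefore $I=J(\lambda)$. ∎
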